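\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Globally hyperbolic spacetimes of small spatial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider globally hyperbolic spacetimes of dimension $n$ satisfying the strong energy condition, and prove a singularity theorem whose only other hypothesis is topological. Unless the fundamental group is virtually nilpotent of rank at most $n-1$, either the age or the remaining lifetime of the universe is at most $C(n)$ times its light-crossing time. This is a lorentzian counterpart of the virtual nilpotency theorem for manifolds of almost nonnegative Ricci curvature, which it contains as a special case. We determine exactly the exceptional topologies in dimension $3+1$. We also show that, outside the nilpotent case, light crosses a future complete universe at most $O(\log t)$ times up to time $t$, as in the flat models.
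\end{abstract}

\maketitle

\section{Introduction}

The flat globally hyperbolic (GH) spacetimes with closed Cauchy hypersurfaces were classified by Barbot \cite{Ba}, after work of Mess, Andersson and Bonsante \cite{Me,An,Bo}. Up to finite coverings, the maximal ones are the translation spacetimes, the Misner spacetimes, and the twisted products of standard spacetimes by flat tori. In the first two families the fundamental group is abelian. In the third it maps onto a hyperbolic lattice, and there is always an initial or a final singularity. So, in the flat case, topology alone can force a big bang or a big crunch.

This classification is a lorentzian version of Bieberbach's theorem. In riemannian geometry, Bieberbach's theorem was the first of a series in which flatness was gradually given up \cite{Gr,FY,CC,KW}. The last result of the series says that a closed manifold whose diameter is small, compared with a lower bound on its Ricci curvature, has virtually nilpotent fundamental group. Our purpose is to prove the lorentzian statement at this level of generality. Flatness is replaced by the \emph{strong energy condition}: $\Ric(v,v)\ge 0$ for every timelike vector $v$. In particular, the results apply to all vacuum spacetimes.

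We first need a measure of the size of space. The \emph{present} of an event $w$ in a spacetime $M$ is the set
\[ P(w)=M\setminus\bigl(I^-(w)\cup I^+(w)\bigr), \]
already used by Bartnik \cite{Bar}. Its \emph{thickness} $\Delta(w)$ is the supremum of the lengths (proper times) of the causal curves contained in $P(w)$. For a subset $\Sigma$ of $M$ we define three numbers, possibly infinite:
\begin{itemize}
\item the \emph{crossing time} $\Delta(\Sigma)=\sup_{w\in\Sigma}\Delta(w)$;
\item the \emph{age} $T^-(\Sigma)$, the supremum of the lengths of future directed causal curves ending on $\Sigma$;
\item the \emph{remaining lifetime} $T^+(\Sigma)$, the supremum of the lengths of those starting on $\Sigma$.
\end{itemize}
For a slice of a static product ${\mathbb R}\times S$, the crossing time is twice the diameter. More generally, let $S_-,S,S_+$ be Cauchy hypersurfaces such that every point of $S$ sees all of $S_-$ and is seen by all of $S_+$. Then $\Delta(S)$ is at most the maximal proper time from $S_-$ to $S_+$.

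The \emph{rank} of a finitely generated virtually nilpotent group will mean its Hirsch length.

\begin{thm}\label{sing}
For every $n\ge2$ there is $\varepsilon(n)>0$ with the following property. Let $M$ be a GH spacetime of dimension $n$ satisfying the strong energy condition. If $\pi_1(M)$ is not virtually nilpotent of rank at most $n-1$, then every Cauchy hypersurface $S$ satisfies
\[ \min\bigl(T^-(S),T^+(S)\bigr)\le \frac{\Delta(S)}{\varepsilon(n)}. \]
\end{thm}

As in Hawking's theorem \cite{HE}, the conclusion bounds the length of \emph{all} timelike curves on one side of $S$. But nothing is assumed about the mean curvature or the induced metric of $S$. There is no trapped surface and no genericity condition.

Theorem \ref{sing} follows from a more flexible statement. It allows a positive cosmological constant, and it applies to a part of space, for instance a part which stays away from black holes.

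\begin{thm}\label{main}
For every $n\ge 2$ there are $\varepsilon(n)>0$ and $C(n)$ with the following property. Let $M$ be a GH spacetime of dimension $n$, let $\Sigma\subset M$ be a nonempty path-connected achronal subset, and let $0<L<\infty$. Assume that $\Ric(v,v)\ge-(n-1)/L^2$ for all unit timelike vectors $v$, and that
\[ T^-(\Sigma)\ge L,\qquad T^+(\Sigma)\ge L,\qquad \Delta(\Sigma)\le\varepsilon(n)L. \]
Then the image of $\pi_1(\Sigma)$ in $\pi_1(M)$ is virtually nilpotent of rank at most $n-1$. Moreover, it has a finite-by-nilpotent subgroup of index at most $C(n)$.
\end{thm}

The bound on the rank is optimal, and ``nilpotent'' cannot be replaced by ``abelian'' (\S\ref{cones}). In dimension $3+1$ we get a complete answer.

\begin{thm}\label{four}
For a closed connected orientable $3$-manifold $S$, the following are equivalent:
\begin{enumerate}
\item $S$ is a Cauchy hypersurface of spacetimes satisfying the strong energy condition in which $\Delta(S)$ is finite and $\min(T^-(S),T^+(S))/\Delta(S)$ is arbitrarily large;
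\item $S$ is finitely covered by ${\mathbb S}^3$, by ${\mathbb S}^2\times{\mathbb S}^1$, by the $3$-torus, or by a Heisenberg nilmanifold.
\end{enumerate}
For all other $S$, the ratio is bounded by a universal constant.
\end{thm}

In the flat cone over a closed hyperbolic manifold, the time needed for $i$ successive crossings grows exponentially with $i$. This behaviour is forced by the topology.

\begin{cor}\label{log}
Let $M$ be as in Theorem \ref{sing}, with $\pi_1(M)$ not virtually nilpotent of rank at most $n-1$, and assume that $M$ is future timelike geodesically complete. Let $S_0,S_1,\dots$ be Cauchy hypersurfaces such that every point of $S_{i+1}$ is in the chronological future of every point of $S_i$. Let $t_i$ be the maximal proper time from $S_0$ to $S_i$. Then $t_{i+3}\ge(1+\varepsilon(n))\,t_i$ for all $i$.
\end{cor}

Let us describe the proof. As in \cite[\S7.4]{Ba}, we ask how many copies of one event are visible from another. The riemannian arguments count lifts by means of the volume of balls \cite{Mi}. Here there are no balls, and no spatial metric over which we have any control. We count instead the homotopy classes of timelike curves which lose at most a given amount $e$ of proper time.

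The key observation is that if a geodesic loses at most $2e$, then one of its two halves loses at most $e$. We shorten it towards the past or towards the future accordingly, and average over both endpoints. This gives a doubling inequality, hence an approximate group, to which the theorem of Breuillard, Green and Tao \cite{BGT} applies. Two versions of the same estimate with sharp constants then bound the index and the rank. The pieces are assembled in \S\ref{summary}.

There are several related works. The use of approximate groups under a riemannian Ricci bound comes from \cite{BGT}, where the idea is attributed to Petrunin. The riemannian rank bound is in \cite{KW}. In the limiting case where $M$ is timelike complete in both directions, Bartnik's conjecture \cite{Bar} asserts that a spatially closed spacetime with the strong energy condition is a static product, so that its group is virtually abelian by \cite{CG}. Proofs have recently been announced in \cite{MO,Pr}; see also \cite{Min}. We do not use them.

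Theorem \ref{sing} is a finite time version of that topological conclusion. In riemannian geometry such versions were first derived from the almost splitting theorem \cite{CC}. A lorentzian almost splitting theorem was proved in \cite{GG} under a bound on timelike \emph{sectional} curvature, and the same paper observes that it fails for Ricci flat spacetimes. Theorem \ref{main} shows that the conclusion on the fundamental group survives. For doubling properties of causal diamonds, see \cite{CGS}. Finally, the topological singularity theorems of Gannon \cite{Ga} and of Galloway and Ling \cite{GL} need only the null energy condition. They assume asymptotic flatness, or expansion in all directions, and produce one incomplete null geodesic.

\section{Preliminaries}

\subsection{Spacetimes}
A spacetime is a smooth, connected, time oriented lorentzian manifold of signature $(-,+,\dots,+)$. We refer to \cite{BEE} for the following facts. We write $p\ll q$ for $q\in I^+(p)$. We denote by $d(p,q)$ the supremum of the lengths of future directed causal curves from $p$ to $q$, with $d(p,q)=0$ if there is none.

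In a GH spacetime, $d$ is finite and continuous, and the sets $J^+(p)\cap J^-(q)$ are compact. If $p\ll q$, then $d(p,q)$ is the length of a timelike geodesic, which is called maximal. For a given $p$, this geodesic is unique for almost every $q\in I^+(p)$, since the timelike cut locus has measure zero.

\subsection{Homotopy classes}
Let $M$ be GH. Its Cauchy hypersurfaces are achronal and are deformation retracts of $M$. Its universal covering $\widetilde M$ is GH.

Let $\Pi(p,q)$ be the set of homotopy classes of paths from $p$ to $q$. We write $ab$ for $a$ followed by $b$. Once a lift $\tilde p$ is fixed, the classes starting at $p$ are identified with the points of $\widetilde M$.

A class $c$ is \emph{causal} if it contains a future directed causal curve. We then denote by $\ell(c)$ the maximal length of such a curve. It is the value of $d$ between the corresponding points of $\widetilde M$. Each $\Pi(p,q)$ contains only finitely many causal classes, because $J^+(\tilde p)$ meets the preimage of a Cauchy hypersurface through $q$ in a compact set.

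\subsection{Volume comparison}
Curvature enters the proof only through the next lemma and its time reverse. For $0<t<d(p,x)$, let $R_t(x)$ be the point at distance $t$ before $x$ on the maximal geodesic from $p$ to $x$. It is defined for almost every such $x$.

\begin{lem}\label{BG}
Let $p$ be a point of a GH spacetime of dimension $n$ in which $\Ric(v,v)\ge-(n-1)\kappa^2$ for unit timelike $v$, with $\kappa>0$. Let $0<t<l$. Let $U\subset\{d(p,\cdot)\ge l\}$ and $W\supset R_t(U)$ be measurable sets. Then for every measurable $\psi\ge0$,
\[ \int_U\psi\circ R_t\;\le\;\Bigl(\frac{l}{l-t}\Bigr)^{n-1}\exp\bigl((n-1)\kappa t\bigr)\int_W\psi. \]
\end{lem}

\begin{proof}
Outside the cut locus, write $x=\exp_p(rv)$ with $v$ a unit vector, and write the volume element as $J(r,v)\,dr\,dv$. By the lorentzian Bishop inequality (see \cite{ES}), the ratio $J(r,v)/\sinh^{n-1}(\kappa r)$ is nonincreasing in $r$ up to the cut point. The map $R_t$ is $(r,v)\mapsto(r-t,v)$, which is injective. The logarithmic derivative of $\sinh(x)/x$ is at most $1$, so
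\[ \frac{\sinh\kappa r}{\sinh\kappa(r-t)}\le \frac{r}{r-t}\exp(\kappa t)\le\frac{l}{l-t}\exp(\kappa t)\qquad(r\ge l).\qedhere \]
\end{proof}

\section{Lorentzian cones}\label{cones}

Let $(S,h)$ be a closed riemannian manifold of dimension $n-1$ and diameter $r$. Its \emph{cone} is $(0,\infty)\times S$ with the metric $-dt^2+t^2h$. When $h$ is hyperbolic, this is a radiant standard spacetime of \cite{Ba}.

The cone is conformal to a static product with time coordinate $\log t$. Hence it is GH, and the present of a point of $S=\{t=1\}$ lies in $\{|\log t|\le r\}$. Therefore
\[ T^-(S)=1,\qquad T^+(S)=\infty,\qquad\Delta(S)\le2\sinh r. \]
The Ricci tensor of the cone is the pull-back of $\Ric_h+(n-2)h$. So the strong energy condition holds as soon as $\Ric_h\ge-(n-2)h$. We obtain:

\begin{prop}\label{examples}
Suppose that $S$ carries metrics with $\Ric_h\ge-(n-2)h$ and arbitrarily small diameter. Then $S$ is a Cauchy hypersurface of spacetimes satisfying the strong energy condition in which $\min(T^-(S),T^+(S))/\Delta(S)$ is arbitrarily large.\qed
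\end{prop}

This applies to manifolds of nonnegative Ricci curvature, by rescaling. It also applies to infranilmanifolds, which are almost flat \cite{Gr} and whose groups have rank $n-1$. In the other direction, Theorem \ref{sing} applied to cones gives back the virtual nilpotency and the rank bound for manifolds of almost nonnegative Ricci curvature.

\section{Around Gromov's theorem on groups of polynomial growth}\label{groups}

This section is purely algebraic. Functions on a group $G$ are finitely supported, and $\|\cdot\|$ is the $\ell^1$-norm. For $U\subset G$ we write $f(U)=\sum_{x\in U}f(x)$.

\subsection{A discrete Pr\'ekopa--Leindler inequality}
We adapt a known method. See \cite{GT,GM} for the abelian case, and \cite{Ta} for the induction in nilpotent Lie groups.

\begin{defi}
A finite subset $Q$ of a group $G$ has \emph{gain} $m$ in $G$ if $\|H\|\ge m\sqrt{\|f\|\,\|g\|}$ whenever $f,g,H:G\to[0,\infty)$ satisfy
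\[ H(aqb)\ge\sqrt{f(a)g(b)}\qquad\text{for all }a,b\in G,\ q\in Q. \]
\end{defi}

\begin{lem}\label{gain}
\begin{enumerate}
\item If $Q$ has gain $m$ in a subgroup $N$ of $G$, it has gain $m$ in $G$. In particular $\{1\}$ has gain $1$ in every group.
\item The set $\{0,1\}$ has gain $2$ in ${\mathbb Z}$.
\item Let $N$ be normal in $G$. If $Q$ has gain $m$ in $N$, and the image of a finite set $Q'\subset G$ has gain $m'$ in $G/N$, then $QQ'$ has gain $mm'$ in $G$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $f$ and $g$ are nonzero.

(1) Apply the definition in $N$ to the functions $f(a\,\cdot)$, $g(\cdot\,b)$ and $H(a\cdot b)$. This gives $H(aNb)\ge m\sqrt{f(aN)g(Nb)}$. Let $\alpha=\max_a f(aN)$ and $\beta=\max_b g(Nb)$. Fix $b$ with $g(Nb)=\beta$ and sum over the cosets $aN$. Since $\sqrt{f(aN)}\ge f(aN)/\sqrt\alpha$, we get $\|H\|\ge m\sqrt{\beta/\alpha}\,\|f\|$. Symmetrically, $\|H\|\ge m\sqrt{\alpha/\beta}\,\|g\|$. Multiply these two inequalities.

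(2) By homogeneity we may assume $\max f=\max g=1$. For $0<s<1$, the set $\{H>s\}$ contains $\{f>s\}+\{0,1\}+\{g>s\}$. Since $|U+V|\ge|U|+|V|-1$ for nonempty finite sets of integers, this sum has at least $|\{f>s\}|+|\{g>s\}|$ elements. Integrating in $s$ gives $\|H\|\ge\|f\|+\|g\|\ge2\sqrt{\|f\|\,\|g\|}$.

(3) Fix $a,b\in G$ and $q'\in Q'$. For $u,v\in N$ and $q\in Q$ we have
\[ H(a\,uqv\,q'b)\ge\sqrt{f(au)\,g(q'^{-1}vq'b)}. \]
Hence $H(aNq'b)\ge m\sqrt{f(aN)g(Nb)}$. Now apply the definition in $G/N$ to the push-forwards of $f$, $g$ and $H/m$.
\end{proof}

\subsection{Almost invariant functions on approximate groups}
We use the following result of Breuillard, Green and Tao \cite[Corollary 1.7]{BGT}.

\begin{thm}\label{bgt}
For every $K\ge1$ there is $K'$ with the following property. Let $A,B$ be nonempty finite subsets of a group $G$ with $|AB|\le K|A|^{1/2}|B|^{1/2}$. Then $A$ is covered by at most $K'$ translates of a subgroup $G_0$, and $G_0$ has a finite normal subgroup whose quotient is finitely generated and nilpotent of step at most $K'$.
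\end{thm}

\begin{prop}\label{algebra}
For all integers $K,n\ge1$ there are $\eta>0$ and $C$ with the following property. Let $A,B$ be nonempty finite subsets of a group $G$ with $|AB|\le K\min(|A|,|B|)$. Let $f\ge0$ be a nonzero function supported in $A$. Let $\Gamma$ be a subgroup of $G$ generated by elements $\gamma$ such that $\|f(\cdot\,\gamma)-f\|\le\eta\|f\|$. Then:
\begin{enumerate}
\item $\Gamma$ has a finitely generated finite-by-nilpotent subgroup of index at most $C$. In particular it is virtually nilpotent.
\item If $\Gamma$ has rank at least $n$, and $g,H\ge0$ satisfy $H(ab)\ge\sqrt{f(a)g(b)}$ for all $a,b\in G$, then $\|H\|\ge\frac9{10}\,2^n\sqrt{\|f\|\,\|g\|}$.
\end{enumerate}
\end{prop}

\begin{proof}
By a \emph{word} we mean a word in the given generators of $\Gamma$ and their inverses. A word $\gamma$ of length $i$ satisfies $\|f(\cdot\,\gamma)-f\|\le i\eta\|f\|$.

(1) Take $G_0$ and an integer $K'$ from Theorem \ref{bgt}. After conjugating $G_0$ if necessary, some left coset of $G_0$ contains a subset $A_0\subset A$ with $|A_0|\ge|A|/K'$. For $b\in B$ in distinct right cosets of $G_0$, the sets $A_0b\subset AB$ are disjoint. So $B$ meets at most $KK'$ right cosets, and one of them contains a subset $B_0\subset B$ with $|B_0|\ge|B|/(KK')$. The same argument with the sets $aB_0$ shows that $A$ meets at most $k=K^2K'$ left cosets of $G_0$. Hence $f(xG_0)\ge\|f\|/k$ for some $x$.

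Assume $\eta\le1/(4k^2)$. Then $f(xG_0\gamma)\ge\|f\|/(2k)$ for every word $\gamma$ of length at most $2k$. Let $\Gamma_1=\Gamma\cap G_0$, and suppose that its index in $\Gamma$ exceeds $2k$. The Schreier graph is connected, so these words represent at least $2k+1$ cosets $\Gamma_1\gamma$. The corresponding sets $xG_0\gamma$ are disjoint and have total mass greater than $\|f\|$, a contradiction. So (1) holds with $C=2k$.

(2) By Schreier's lemma, $\Gamma_1$ is generated by words of length at most $4k$. Its quotient by a finite normal subgroup is nilpotent of step at most $K'$. Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be the preimage of the lower central series of this quotient. Each abelian group $\Gamma_i/\Gamma_{i+1}$ is generated by $i$-fold commutators of the generators of $\Gamma_1$. These are words of length at most some $l=l(K)$.

Choose among them a maximal linearly independent family in each $\Gamma_i/\Gamma_{i+1}$, and refine the series by adding the elements of this family one at a time. We obtain a subnormal series of $\Gamma_1$ in which at least $n$ factors are infinite cyclic and generated by a word of length at most $l$. Use Lemma \ref{gain}(2) for $n$ of these factors, and the set $\{1\}$ for all the other factors. By parts (3) and (1) of the lemma, there is a set $Q$ of at most $2^n$ words of length at most $nl$ which has gain $2^n$ in $G$.

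Put $f'(a)=\min_{q\in Q}f(aq)$. Then $\|f'\|\ge(1-2^nnl\eta)\|f\|$, and $H(aqb)\ge\sqrt{f'(a)g(b)}$ for $q\in Q$. So $\|H\|\ge2^n\sqrt{\|f'\|\,\|g\|}$. This gives (2) if $2^nnl\eta\le1/10$.
\end{proof}

\section{Spacetimes with a thin present}\label{thin}

In this section and the next, we consider a sequence of GH spacetimes $M$ of dimension $n$, of nonempty path-connected achronal subsets $\Sigma\subset M$, and of positive numbers $\delta\to0$, such that
\begin{equation}\label{setting}
\Delta(\Sigma)\le\delta,\qquad T^\pm(\Sigma)\ge1/\delta,\qquad\Ric(v,v)\ge-(n-1)\delta^2
\end{equation}
for unit timelike $v$. We omit the index of the sequence. The word ``eventually'' and the symbol $o(1)$ refer to this sequence, and are uniform in the points of $M$ involved.

\subsection{The defect of a homotopy class}

\begin{lem}
For all $w\in\Sigma$ and $p,q\in M$,
\begin{equation}\label{triangle}
d(p,q)\le d(p,w)+d(w,q)+\delta.
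\end{equation}
\end{lem}

\begin{proof}
A causal curve from $p$ to $q$ consists of three consecutive arcs, possibly empty, contained in $I^-(w)$, $P(w)$ and $I^+(w)$. Their lengths are at most $d(p,w)$, $\delta$ and $d(w,q)$.
\end{proof}

From now on we fix $w\in\Sigma$, and use the continuous function
\[ \tau(x)=d(w,x)-d(x,w) \]
as a clock. It vanishes on $\Sigma$, since $\Sigma$ is achronal. The \emph{defect} of a causal class $c\in\Pi(p,q)$ is
\[ E(c)=\tau(q)-\tau(p)-\ell(c). \]
We put $E(c)=+\infty$ if $c$ is not causal.

\begin{lem}\label{defect}
\begin{enumerate}
\item $E(ab)\le E(a)+E(b)$. If a longest curve of a class $c$ is cut into arcs, the defects of their classes add up to $E(c)$.
\item $E\ge-\delta$.
\item If $p\ll w$, the minimum of $E$ on $\Pi(p,w)$ is $0$. The same holds on $\Pi(w,q)$ if $w\ll q$.
\item Let $w'\in\Sigma$. If $\tau(q)>\delta$, then $\Pi(w',q)$ contains a class of defect at most $\delta$. If $\tau(p)<-\delta$, then $p\ll w'$.
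\item Let $m$ be the point at distance $t$ before $q$ on a longest curve of a class $c\in\Pi(p,q)$. Then
\[ \tau(q)-t-E(c)-\delta\le\tau(m)\le\tau(q)-t+\delta. \]
\end{enumerate}
\end{lem}

\begin{proof}
Points (1) and (3) follow from the definitions. For (2), let $c\in\Pi(p,q)$ be causal. If $q\ll w$ or $w\ll p$, the reverse triangle inequality gives $E(c)\ge0$. Otherwise $\tau(q)-\tau(p)=d(p,w)+d(w,q)$, and we use \eqref{triangle}.

For (4), apply \eqref{triangle} at $w'$. Since $\Sigma$ is achronal, it gives $d(w,q)\le d(w',q)+\delta$ and $d(p,w)\le d(p,w')+\delta$.

For (5), the arc from $m$ to $q$ has defect $\tau(q)-\tau(m)-t$. This number lies between $-\delta$ and $E(c)+\delta$, by (1) and (2).
\end{proof}

\subsection{The volume of slabs}
For an interval $I$, let $V(I)=\vol\tau^{-1}(I)$. The next lemma says that the volume of space is almost constant in time. It resembles the comparison of small balls along a riemannian geodesic in \cite{CN}.

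\begin{lem}\label{slabs}
Let $I,J$ be fixed compact intervals of positive length which do not contain $0$. Eventually $V(I)$ and $V(J)$ are positive and finite, and $V(I)/V(J)\to|I|/|J|$.
\end{lem}

\begin{proof}
By \eqref{setting} and \eqref{triangle}, there are points $o_\pm$ with $\tau(o_\pm)\to\pm\infty$. So the slabs eventually have nonempty interior. It is enough to treat the case $I\subset(0,\infty)$, $J\subset(-\infty,0)$.

If $\tau(q)>0$, a maximal geodesic from $o_-$ to $q$ has defect at most $0$, by comparison with a curve through $w$. Apply Lemma \ref{BG} in $M$ at $o_-$, together with Lemma \ref{defect}(5). For an interval $I'\subset I$ and bounded $t>0$, we get
\[ V(I')\le(1+o(1))\,\vol\Bigl(I^+(o_-)\cap\tau^{-1}\bigl(I'-t+[-\delta,\delta]\bigr)\Bigr). \]
For $t>\max I+\delta$, the set on the right lies in the compact set $J^+(o_-)\cap J^-(w)$. So $V(I)$ is finite.

Now fix an integer $k$ and cut $I$ into $k$ equal intervals. One of them, $I'$, has $V(I')\ge V(I)/k$. Eventually $J$ contains at least $k|J|/|I|-2$ disjoint translates of $I'+[-\delta,\delta]$. Hence
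\[ V(J)\ge(1-o(1))\Bigl(\frac{|J|}{|I|}-\frac2k\Bigr)V(I). \]
Since $k$ is arbitrary, $\liminf V(J)/V(I)\ge|J|/|I|$. Reversing time gives the finiteness of $V(J)$ and the opposite inequality.
\end{proof}

\subsection{Shortening geodesics}
Fix $\rho\in(0,1/10)$, independent of the index of the sequence, and so small that
\[ \lambda:=(1+4\rho)(1-3\rho)^{1-n}\le11/10. \]
Its value will be chosen in \S\ref{summary}. For $s\in\{\rho,1\}$, consider the slabs
\[ X=\tau^{-1}[-1-\rho,-1],\qquad Y_s=\tau^{-1}[s,s+\rho],\qquad Z=\tau^{-1}[-2\rho-2\rho^2,-\rho+\rho^2], \]
and put $Y=Y_1$. We denote by $\avg$ the mean value with respect to volume.

Let $p\in X$, $q\in Y_s$ and $c\in\Pi(p,q)$ with $E(c)\le\rho^2$. For a given $p$ and almost every $q$, each such class has a unique longest curve. We denote by $c^-$ the class obtained by removing from this curve its final arc of length $s+2\rho$.

\begin{lem}\label{shorten}
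Eventually, for $s\in\{\rho,1\}$, every $p\in X$, and every nonincreasing function $\varphi\ge0$ which vanishes for large arguments,
\[ \avg_{q\in Y_s}\sum_{\substack{c\in\Pi(p,q)\\E(c)\le\rho^2}}\varphi\bigl(E(c^-)\bigr)\;\le\;\lambda(1+s)^{n-1}\avg_{m\in Z}\sum_{a\in\Pi(p,m)}\varphi\bigl(E(a)\bigr). \]
Moreover, for every $m\in Z$, the last sum is at most $\sum_{a\in\Pi(p,w)}\varphi(E(a))$.
\end{lem}

\begin{proof}
Regard the classes starting at $p$ as points of $\widetilde M$. Let $U\subset\widetilde M$ be the set of classes which end in $Y_s$ and have defect at most $\rho^2$. Let $W$ be the preimage of $Z$. On $U$ we have $\ell\ge l:=1+s-\rho^2$. With $t=s+2\rho$ we have $c^-=R_t(c)$, and
\[ \frac l{l-t}\le\frac{1+s}{1-3\rho}. \]
By Lemma \ref{defect}(5), $R_t(U)\subset W$ as soon as $\delta\le\rho^2$. Apply Lemma \ref{BG} in $\widetilde M$ with $\psi=\varphi\circ E$ and $\kappa=\delta$. By Lemma \ref{slabs}, $\vol Z/\vol Y_s\to1+3\rho$. The first assertion follows.

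For the second, append a class of defect $0$ from $m$ to $w$. This is a bijection $\Pi(p,m)\to\Pi(p,w)$ which does not increase $E$.
\end{proof}

By Lemma \ref{defect}(1) and (2), we always have
\begin{equation}\label{half}
E(c^-)\le E(c)+\delta.
\end{equation}

When $s=1$, time reversal exchanges $X$ and $Y$. In this case we denote by $c^+$ the class obtained by removing the \emph{initial} arc of length $1+2\rho$. It satisfies \eqref{half} as well, and the time reverse of Lemma \ref{shorten}, in which $q\in Y$ is fixed and one averages over $p\in X$. Since $\ell(c)\le2+2\rho+\delta<2(1+2\rho)$, the arcs $c^-$ and $c^+$ are disjoint. The arc between them has defect at least $-\delta$, so
\begin{equation}\label{halves}
E(c^-)+E(c^+)\le E(c)+\delta.
\end{equation}

\section{Visibility of one event from another}\label{visibility}

We count homotopy classes in two ways. With $x_+=\max(x,0)$, put
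\[ N(p,q;e)=\#\{c\in\Pi(p,q):E(c)\le e\},\qquad F(p,q;e)=\sum_{c\in\Pi(p,q)}\bigl(e-E(c)\bigr)_+. \]
If $\Pi(q,q')$ contains a class of defect at most $e'$, then appending this class gives
\begin{equation}\label{append}
N(p,q;e)\le N(p,q';e+e'),\qquad F(p,q;e)\le F(p,q';e+e').
\end{equation}
The same holds for the first variable. In particular, for $p\in X$ and $q\in Y$,
\begin{equation}\label{below}
N(p,w;e)\le N(p,q;e),\qquad N(w,q;e)\le N(p,q;e).
\end{equation}

\subsection{The doubling inequality}
Put
\[ \nu(e)=\avg_{p\in X}\,\avg_{q\in Y}N(p,q;e),\qquad e_0=\rho^2/10,\qquad D=2^n. \]
Note that $\nu(e_0)\ge1$ and $\lambda2^{n-1}\le D$.

\begin{lem}\label{doubling}
Eventually:
\begin{enumerate}
\item $\nu(e_0)\le D^2N(p,w;2e_0)$ for every $p\in X$, and $\nu(e_0)\le D^2N(w,q;2e_0)$ for every $q\in Y$. In particular $\nu(e_0)$ is finite.
\item $\nu(7e_0)\le(2D)^5\nu(e_0)$.
\end{enumerate}
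\end{lem}

\begin{proof}
(1) Let $e\le\rho^2$. Use \eqref{half} and Lemma \ref{shorten}, with $\varphi$ the indicator function of $(-\infty,e+\delta]$, and then their time reverses. We get
\[ \avg_{q\in Y}N(p,q;e)\le D\,N(p,w;e+\delta),\qquad\avg_{p\in X}N(p,q;e)\le D\,N(w,q;e+\delta), \]
for every $p\in X$ and every $q\in Y$ respectively. With \eqref{below}, for every $p\in X$,
\begin{align*}
\nu(e_0)&\le D\avg_{q\in Y}N(w,q;e_0+\delta)\\
&\le D\avg_{q\in Y}N(p,q;e_0+\delta)\le D^2N(p,w;e_0+2\delta).
\end{align*}
The other inequality is symmetric.

(2) Let $e_0\le e\le6e_0$, and let $c$ be a class from $X$ to $Y$ with $E(c)\le3e/2$. Then $E(c)\le\rho^2$, and by \eqref{halves} we eventually have $E(c^-)+E(c^+)\le2e$. So $E(c^-)\le e$ or $E(c^+)\le e$. Count the classes of the first kind by Lemma \ref{shorten}, and those of the second kind by its time reverse. This gives
\[ \nu(3e/2)\le D\avg_{p\in X}N(p,w;e)+D\avg_{q\in Y}N(w,q;e)\le2D\,\nu(e). \]
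Apply this with $e=(3/2)^ie_0$ for $i=0,\dots,4$, and note that $(3/2)^5>7$.
\end{proof}

\subsection{Choice of two events}
Put
\[ \Phi=e_0\,\nu(e_0)/D^2,\qquad K=8(2D)^5D^2. \]
The constant $K$ depends only on $n$, and not on $\rho$. By Lemma \ref{doubling}, eventually
\begin{equation}\label{counts}
N(p,w;2e_0)\ge\frac\Phi{e_0},\qquad N(w,q;2e_0)\ge\frac\Phi{e_0},\qquad\nu(7e_0)\le\frac{K\Phi}{8e_0}
\end{equation}
for all $p\in X$ and $q\in Y$.

\begin{prop}\label{pair}
Eventually there are $p\in X$, $q\in Y$ and $e^-,e^+\in(0,3e_0]$ such that
\begin{gather*}
F(p,w;e^-)=F(w,q;e^+)=\Phi,\\
F(p,q;e^-+e^+)\le\tfrac85\,2^n\Phi,\qquad N(p,q;7e_0)\le K\Phi/e_0.
\end{gather*}
\end{prop}

\begin{proof}
Let $p\in X$. By Lemma \ref{defect}(3), the continuous function $e\mapsto F(p,w;e)$ vanishes at $0$ and is strictly increasing for $e\ge0$. By \eqref{counts},
\[ F(p,w;3e_0)\ge e_0N(p,w;2e_0)\ge\Phi. \]
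So there is a unique $e^-(p)\in(0,3e_0]$ with $F(p,w;e^-(p))=\Phi$. It depends measurably on $p$. Define $e^+(q)$ for $q\in Y$ in the same way.

Only classes of defect at most $6e_0\le\rho^2$ contribute to $F(p,q;e^-(p)+e^+(q))$. For these classes, \eqref{halves} gives
\[ \bigl(e^-(p)+e^+(q)-E(c)\bigr)_+\le\bigl(e^-(p)-E(c^-)\bigr)_++\bigl(e^+(q)-E(c^+)\bigr)_++\delta. \]
Sum over these classes and average over $X\times Y$. For the first term, fix $p$ and apply Lemma \ref{shorten} with $\varphi(x)=(e^-(p)-x)_+$. The result is at most $\lambda2^{n-1}\Phi$. For the second term, fix $q$ and reverse time. Hence
\[ \avg_{p\in X}\,\avg_{q\in Y}F\bigl(p,q;e^-(p)+e^+(q)\bigr)\le\lambda2^n\Phi+\delta\,\nu(7e_0). \]
By \eqref{counts}, this is eventually at most $\frac65\,2^n\Phi$.

By Markov's inequality, the required bound on $F$ fails on a proportion at most $3/4$ of $X\times Y$. Likewise, by \eqref{counts}, the required bound on $N$ fails on a proportion at most $1/8$. So some pair satisfies both.
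\end{proof}

\subsection{Almost invariance}
Fix $p,q,e^\pm$ as in Proposition \ref{pair}. Define
\[ f(a)=\bigl(e^--E(a)\bigr)_+\qquad\text{for }a\in\Pi(p,w), \]
so that $\|f\|=\Phi$. The group $\pi_1(M,w)$ acts on $\Pi(p,w)$ on the right. Put
\[ \theta=\lambda(1+\rho)^{n-1}-1+4K\delta/e_0. \]

\begin{prop}\label{invariance}
Eventually, the image of $\pi_1(\Sigma,w)$ is contained in a subgroup of $\pi_1(M,w)$ generated by elements $\gamma$ such that $\|f(\cdot\,\gamma)-f\|\le4\theta\|f\|$.
\end{prop}

\begin{proof}
Write $e=e^-$.

\emph{Step 1: the count hardly increases across $\Sigma$.} Apply Lemma \ref{shorten} with $s=\rho$ and $\varphi(x)=(e-x)_+$, and use \eqref{half}. There is $m\in Z$ such that
\[ \avg_{y\in Y_\rho}F(p,y;e-\delta)\le\lambda(1+\rho)^{n-1}F(p,m;e). \]
Let $z$ be the point at distance $2\delta$ before $w$ on a maximal geodesic from $m$ to $w$. Then $\tau(z)=-2\delta$, and both arcs of this geodesic have defect $0$. Let $\beta\in\Pi(z,w)$ be the class of the second arc. By \eqref{append},
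\[ F(p,m;e)\le F(p,z;e)\le F(p,w;e)=\Phi. \]

Let $w'\in\Sigma$. By Lemma \ref{defect}(4) and \eqref{append}, we have $F(p,w';e-2\delta)\le F(p,y;e-\delta)$ for every $y\in Y_\rho$. For the same reason,
\[ N(p,w';e+2\delta)\le N(p,q;e+3\delta)\le K\Phi/e_0. \]
Also $F(p,w';e+2\delta)\le F(p,w';e-2\delta)+4\delta N(p,w';e+2\delta)$. Altogether,
\begin{equation}\label{flux}
F(p,w';e+2\delta)\le F(p,z;e)+\theta\Phi\qquad\text{for every }w'\in\Sigma.
\end{equation}

\emph{Step 2: causal bigons almost preserve $f$.} Define $u=(e-E)_+$ on $\Pi(p,z)$, and $u_{w'}=(e+2\delta-E)_+$ on $\Pi(p,w')$. Every causal class $b\in\Pi(z,w')$ has defect $2\delta-\ell(b)\le2\delta$. So $u_{w'}(\cdot\,b)\ge u$ pointwise, and \eqref{flux} gives
\[ \|u_{w'}(\cdot\,b)-u\|\le\theta\Phi. \]
If $b'\in\Pi(z,w')$ is another causal class, then $u(\cdot\,bb'^{-1})$ is also within $\theta\Phi$ of $u_{w'}(\cdot\,b)$. Hence $\|u(\cdot\,bb'^{-1})-u\|\le2\theta\Phi$.

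Similarly $u\le f(\cdot\,\beta)\le u_w(\cdot\,\beta)$, so $\|f(\cdot\,\beta)-u\|\le\theta\Phi$. It follows that every element
\begin{equation}\label{bigon}
\gamma=\beta^{-1}bb'^{-1}\beta,\qquad b,b'\in\Pi(z,w')\text{ causal},\quad w'\in\Sigma,
\end{equation}
satisfies $\|f(\cdot\,\gamma)-f\|\le4\theta\Phi$.

\emph{Step 3: the loops of $\Sigma$ are products of causal bigons.} By Lemma \ref{defect}(4), $\Sigma\subset I^+(z)$. So every point of $\Sigma$ has a lift in the open set $I^+(\tilde z)\subset\widetilde M$. By compactness, a loop $\alpha$ in $\Sigma$ based at $w$ can be cut into arcs $\alpha_1,\dots,\alpha_k$, each of which has a lift contained in $I^+(\tilde z)$. This means that there are causal classes $b_i$, from $z$ to the initial point of $\alpha_i$, such that $b_i\alpha_i$ is also causal. Then
\[ \beta\alpha\beta^{-1}=\bigl(\beta\,b_1^{-1}\bigr)\bigl((b_1\alpha_1)b_2^{-1}\bigr)\cdots\bigl((b_{k-1}\alpha_{k-1})b_k^{-1}\bigr)\bigl((b_k\alpha_k)\beta^{-1}\bigr). \]
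So $\alpha$ is a product of elements of the form \eqref{bigon}.
\end{proof}

\section{Summary of the proof}\label{summary}

\subsection{Proof of Theorem \ref{main}}
The constants are chosen in the following order. The integer $K$ of \S\ref{visibility} depends only on $n$. Proposition \ref{algebra} gives $\eta$ and $C=C(n)$. We then fix $\rho\in(0,1/10)$ so small that
\[ \lambda\le11/10\qquad\text{and}\qquad4\bigl(\lambda(1+\rho)^{n-1}-1\bigr)<\eta. \]

Suppose that no $\varepsilon(n)$ works with this $C(n)$. Then there is a sequence of counterexamples with $\Delta(\Sigma)\le\delta^2L$ and $\delta\to0$. After rescaling the metrics so that $L=1/\delta$, we are in the situation \eqref{setting}. Take a term of the sequence to which Propositions \ref{pair} and \ref{invariance} apply, and for which $4\theta\le\eta$.

Choose a class from $p$ to $w$ and a class from $w$ to $q$. This identifies $\Pi(p,w)$, $\Pi(w,q)$ and $\Pi(p,q)$ with $G=\pi_1(M,w)$, and concatenation with the product of $G$. Put
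\[ A=\{a\in\Pi(p,w):E(a)\le3e_0\},\qquad B=\{b\in\Pi(w,q):E(b)\le3e_0\}. \]
By \eqref{counts} and Proposition \ref{pair},
\[ |AB|\le N(p,q;7e_0)\le K\Phi/e_0\le K\min(|A|,|B|). \]
The function $f$ is supported in $A$. Let $\Gamma$ be the subgroup given by Proposition \ref{invariance}. By Proposition \ref{algebra}(1), it has a finitely generated finite-by-nilpotent subgroup of index at most $C$.

Now put $g=(e^+-E)_+$ on $\Pi(w,q)$, and $H=\frac12(e^-+e^+-E)_+$ on $\Pi(p,q)$. If $f(a)$ and $g(b)$ are both positive, then
\[ H(ab)\ge\tfrac12\bigl(f(a)+g(b)\bigr)\ge\sqrt{f(a)g(b)}. \]
If one of them vanishes, the inequality $H(ab)\ge\sqrt{f(a)g(b)}$ is trivial. Moreover $\|f\|=\|g\|=\Phi$. If $\Gamma$ had rank at least $n$, Proposition \ref{algebra}(2) would give $\|H\|\ge\frac9{10}2^n\Phi$. But Proposition \ref{pair} says that $\|H\|\le\frac45\,2^n\Phi$. So $\Gamma$ has rank at most $n-1$.

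These properties pass to subgroups of $\Gamma$, and in particular to the image of $\pi_1(\Sigma)$. Hence the chosen term is not a counterexample, a contradiction.\qed

\subsection{Proof of Theorem \ref{sing}}
If the inequality fails, choose a finite $L$ with $\Delta(S)/\varepsilon(n)<L\le\min(T^-(S),T^+(S))$. Apply Theorem \ref{main} to $\Sigma=S$. Since $\pi_1(S)=\pi_1(M)$, this contradicts the hypothesis on $\pi_1(M)$.\qed

\subsection{Proof of Theorem \ref{four}}
We use the following consequence of the geometrization theorem (see \cite[Chapter 1]{AFW}). A closed orientable $3$-manifold has virtually nilpotent fundamental group if and only if it satisfies (2), and it is then modelled on ${\mathbb S}^3$, ${\mathbb S}^2\times{\mathbb R}$, euclidean space or $\mathrm{Nil}$.

If (2) fails, Theorem \ref{sing} bounds the ratio by $1/\varepsilon(4)$. If (2) holds, then $S$ has a metric of nonnegative curvature or is an infranilmanifold, and Proposition \ref{examples} gives (1).\qed

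\subsection{Proof of Corollary \ref{log}}
Let $s_i$ be the maximal proper time from $S_{i+1}$ to $S_{i+3}$. The present of a point of $S_{i+2}$ lies between these two hypersurfaces, so $\Delta(S_{i+2})\le s_i$. We also have $T^-(S_{i+2})\ge t_i$ and $T^+(S_{i+2})=\infty$. Theorem \ref{sing} gives $s_i\ge\varepsilon(n)t_i$.

Any causal curve from $S_0$ to $S_i$ can be joined causally to any causal curve from $S_{i+1}$ to $S_{i+3}$. Hence $t_{i+3}\ge t_i+s_i\ge(1+\varepsilon(n))t_i$.\qed

\begin{rem}
The proof gives no explicit value of $\varepsilon(n)$, because the constant in Theorem \ref{bgt} is not explicit in \cite{BGT}. Two features of the riemannian theorem of \cite{KW} are not obtained here. The first is a bound on the index of a \emph{nilpotent} subgroup: we do not control the finite kernel. The second is a version for spacetimes which are small in some directions only, such as the twisted products of \cite{Ba} with small torus fibres.
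\end{rem}

\end{document}
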